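\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sinc}{\operatorname{sinc}}

\begin{document}

\title{Infinite Conductivity from Off--Diagonal Long--Range Order in
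Disordered Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use the conductivity measure that \cite{BPH} derives from the second
principle of thermodynamics to prove that superconducting order forces the
DC--conductivity to be infinite. This holds at every positive temperature for
all three--dimensional lattice systems of fermions or spins with a
finite--range, charge--conserving and possibly random interaction. In other
words, the Mermin--Wagner theorem extends to dimension three for systems of
finite conductivity. The main tool is a Harnack inequality for the
conductivity at finite wave length, which follows from the positivity of the
heat production and Lieb--Robinson bounds. For clean two--dimensional systems
we show that algebraic order forces a positive Drude weight, with the
constant predicted by Nelson and Kosterlitz. We also prove that condensed
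hard--core bosons have a positive Drude weight.
\end{abstract}

\tableofcontents

\section{Introduction}

Yang proposed in \cite{Yang} to characterize superconductors and superfluids
by \emph{off--diagonal long--range order} (ODLRO). For lattice electrons in an
equilibrium state $\varrho$, this means that
\begin{equation}\label{odlro}
\limsup_{|x|\to\infty}\big|\varrho\big(a^*_{x,\downarrow}a^*_{x,\uparrow}
a_{0,\uparrow}a_{0,\downarrow}\big)\big|>0\ .
\end{equation}
This condition is static. The phenomenon it is meant to explain is dynamical:
the electrical resistance vanishes. The problem we address is whether the
former implies the latter.

Several other consequences of (\ref{odlro}) are known. Sewell
\cite{Sew1,Sew2} and Nieh, Su and Zhao \cite{NSZ} deduced from it the
exclusion of uniform magnetic fields and flux quantization. Tasaki and
Watanabe \cite{TW} showed that it closes the charge gap. Lieb, Seiringer and
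Yngvason \cite{LSY} proved superfluidity, defined by the energy of a twist,
for Bose gases in the Gross--Pitaevskii limit. In physics, infinite
conductivity is explained by a positive phase stiffness \cite{SWZ}, which
Josephson's relation \cite{Jos} links to the order parameter once the phase
correlations are assumed to have their spin--wave form. We know of no earlier
derivation of infinite conductivity from (\ref{odlro}) alone. The implication
is not a formality, since condensates without superfluid response do occur in
other settings \cite{KMSY,LHS}.

Our starting point is the work \cite{BPH} of Bru, de Siqueira Pedra and
Hertling on free fermions, which builds on \cite{KLM} and is extended to
interacting ones in \cite{BP1}. They observed that the heat produced by a
cyclic electric field is a quadratic form whose kernel is the conductivity.
This form is positive because equilibrium states are passive \cite{PW}, so a
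theorem of Bochner type turns it into a positive measure. The fields in
\cite{BPH} have a wave length that tends to infinity at fixed duration. We
apply the same positivity to fields whose wave length is comparable to the
distance a signal travels during the process.

We consider fermions or spins on $\Z^d$ with a bounded, finite--range,
charge--conserving interaction, in a KMS state at inverse temperature
$\beta\in(0,\infty)$. Interaction and state may be random, provided their
joint law is translation invariant. Let $\Sigma(t)$ be the macroscopic
conductivity and $\mu$ the conductivity measure. The response to a field that
is switched on at rate $\eps>0$ is given by
\[
\int_0^\infty \e^{-\eps t}\,\Sigma(t)\,\dd t
=\int_\R\frac{\eps}{\eps^2+\nu^2}\,\mu(\dd\nu)\ .
\]
Write $\sigma(\eps)$ for the largest eigenvalue of this matrix. Our main
result is that ODLRO implies
\begin{equation}\label{intro main}
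\int_0^1\frac{\eps^{d-4}}{\sigma(\eps)+\eps}\,\dd\eps<\infty\ ,
\qquad\text{and hence, for }d=3,\qquad
\lim_{\eps\downarrow0}\sigma(\eps)=\infty\ .
\end{equation}
No clustering, reflection positivity, small parameter or hydrodynamic
hypothesis is needed. Since $\eps\sigma(\eps)$ is bounded,
(\ref{intro main}) also contains the absence of ODLRO for $d\le2$
\cite{MW,Hoh}.

The heuristic picture is as follows. Apply a voltage pulse of duration $T$ to
a ball of radius $L$. If $T$ is shorter than the time $L/v$ that a signal needs
to reach the center, the only effect there is to rotate the phase of the order
parameter. For a rotation of order one, Joule's law suggests a heat production
of order $\sigma L^{d-2}/T\sim\sigma L^{d-3}$. If $d=3$ and $\sigma$ is
finite, this is bounded, and it becomes arbitrarily small when the rotation is
shared among many scales. An equilibrium state cannot be changed at no cost,
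so the order parameter must vanish. The weak point of this reasoning is that
$\sigma$ only describes homogeneous fields. We repair it by showing that the
dissipative part of the conductivity is, up to a small error, a
\emph{positive harmonic function} of the complexified wave number. Harnack's
inequality then compares wave number $1/L$ with wave number zero.

In two dimensions, (\ref{odlro}) is replaced by algebraic decay. For
non--random interactions we prove that, if the correlations of an observable of
charge $q$ decay no faster than $|x|^{-\eta}$, then some translation invariant
equilibrium state has a Drude weight
\begin{equation}\label{intro 2d}
\|\mu(\{0\})\|\ \ge\ \frac{q^2}{2\pi\beta\eta}\ .
\end{equation}
Read as a bound on $\eta$, this sharpens the estimates of \cite{KT1,BFU}, which
involve the size of the hopping terms in place of the Drude weight.

The principal statements are Theorem \ref{thm harnack} (Harnack inequality),
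Theorem \ref{thm main} with Corollary \ref{cor main} (infinite conductivity),
Theorem \ref{thm 2d} (two dimensions) and Theorem \ref{thm xy} (hard--core
bosons). They are arranged in the following way:
\begin{itemize}
\item Section \ref{sec setup} describes the systems and the notion of order.
\item Section \ref{sec heat} constructs conductivity measures at all wave
vectors from the heat production and compares them with the macroscopic one.
\item Section \ref{sec results} states the results on infinite conductivity.
\item Section \ref{sec proofs} contains the proofs.
\end{itemize}

\begin{remark}[Origin of the methods]\mbox{}\newline
Smearing a charge in space and time is standard in proofs of Goldstone's
theorem \cite{KRS,LPW}. Sharing a rotation among many scales is the mechanism
of the Mermin--Wagner theorem, see \cite{FP}. That a finite signal speed makes
response functions analytic in a tube goes back to Leontovich \cite{Leo}, and
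their positivity there for strictly causal passive systems is part of
Vladimirov's theory \cite{Vla}. The complex rotations used in two dimensions
are due to McBryan and Spencer \cite{MS}, in the quantum form of Koma and Tasaki
\cite{KT1}. Improving such a rotation by a local corrector is an idea from
homogenization theory. Theorem \ref{thm xy} combines Gaussian domination
\cite{DLS} with the reasoning behind Josephson's relation.
\end{remark}

\begin{remark}[What is not proved]\mbox{}\newline
For a general three--dimensional system we prove that the conductivity
diverges, but not that $\mu$ has an atom at zero. For anisotropic systems the
conclusion concerns the best conducting direction. Long--range Coulomb forces
and ground states are not treated.
\end{remark}

\begin{notation}[Constants]\mbox{}\newline
The letter $D$ stands for a finite positive constant whose value may change at
each occurrence. Except in Section \ref{sec rot}, it depends only on $d$, on the
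data $r,J,\|n_0\|$ introduced below, on a fixed cutoff function, and on the
local observable $B$ if one is present.
\end{notation}

\section{Setup of the Problem}\label{sec setup}

\subsection{Observables and Charge}

Let $\Lambda_R:=\{x\in\Z^d:|x|\le R\}$, with $|\cdot|$ the Euclidean norm. The
$C^*$--algebra $\U$ is either the CAR algebra of finitely many species of
fermions on $\Z^d$ or the quasi--local algebra of a spin system with a fixed
finite--dimensional state space per site. For finite $X\subset\Z^d$, the
elements supported in $X$ form a matrix algebra $\U_X$. Such elements are
called \emph{local}. An even element commutes with every element of disjoint
support; for spins, all elements count as even. The translations are denoted
by $\chi_x$, $x\in\Z^d$.

We fix an even self--adjoint $n_0\in\U_{\{0\}}$, the charge at the origin, and
set
\[
n_x:=\chi_x(n_0)\ ,\qquad N(g):=\sum_x g(x)\,n_x
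\]
for finitely supported $g:\Z^d\to\R$. A local element $B$ has \emph{charge}
$q\in\R$ if $\sum_x[n_x,B]=qB$. It is \emph{neutral} if $q=0$. For instance,
if $n_x$ is the particle number, the pair $a_{0,\uparrow}a_{0,\downarrow}$ has
charge $-2$.

\subsection{Random Dynamics and Equilibrium States}

Disorder is described by a probability space $\Omega$, with expectation $\E$,
and a measure--preserving action $(\vartheta_x)_{x\in\Z^d}$. Fix $r,J\ge1$. Let
$\omega\mapsto h_0^{(\omega)}\in\U_{\Lambda_r}$ be measurable, with even,
self--adjoint, neutral values of norm at most $J$. The formal Hamiltonian is
$\sum_xh_x^{(\omega)}$, where
$h_x^{(\omega)}:=\chi_x(h_0^{(\vartheta_x\omega)})$. We usually omit $\omega$.

We recall some standard facts \cite{LR,BR,BP2,NSY}. The derivation
$A\mapsto i\sum_x[h_x,A]$ on local elements is closable, and its closure
$\delta$ generates a group $(\tau_t)_{t\in\R}$ of automorphisms. There is a
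velocity $v\ge1$, depending only on $d,r,J$, for which the
\emph{Lieb--Robinson bound}
\begin{equation}\label{LR}
\|[\tau_t(A),A']\|\le D\,|X|\,\|A\|\,\|A'\|\,
\e^{2(v|t|-\mathrm{dist}(X,Y))}
\end{equation}
holds for all even $A\in\U_X$ and all $A'\in\U_Y$. The same bound holds for the
dynamics generated by any finite subfamily of the $h_x$.

Fix $\beta\in(0,\infty)$. Equilibrium is described by a weak$^*$--measurable
family of $(\tau^{(\omega)},\beta)$--KMS states $\varrho=\varrho^{(\omega)}$
such that
\begin{equation}\label{cov}
\varrho^{(\omega)}\circ\chi_x=\varrho^{(\vartheta_x\omega)}\ ,\qquad
x\in\Z^d\ .
\end{equation}
KMS states are stationary: $\varrho\circ\tau_t=\varrho$. We assume neither
ergodicity nor uniqueness. The choice of the state may be part of $\omega$, so
that periodic states and translation covariant metastates are covered. A
typical example is the attractive Hubbard model with a bounded random
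potential.

\subsection{Off--Diagonal Long--Range Order}

For a local element $B$ and $R\ge1$, let
\[
m_R(B):=\sup\big\{|\varrho(AB)|:\ A\text{ local, supported outside }\Lambda_R,\
\|A\|\le1\big\}\ .
\]
This random variable decreases, as $R\to\infty$, to a limit $m_\infty(B)$.

\begin{definition}[ODLRO]\label{def odlro}\mbox{}\newline
The system has ODLRO if $\E[m_\infty(B)^2]>0$ for some local $B$ of non--zero
charge.
\end{definition}

This is a weak requirement. It holds if $\varrho(B)\neq0$ with positive
probability, and also if $\varrho$ is gauge invariant and satisfies
(\ref{odlro}) with positive probability. The phase of the order parameter may
vary randomly in space.

\section{Conductivity Measures from Heat Production}\label{sec heat}

\subsection{Cyclic Processes}

For self--adjoint $C,C'$ in the domain of $\delta$, define
\[
\Q(C,C'):=\varrho\big(i[\delta(C),C']\big)\ ,\qquad \Q(C):=\Q(C,C)\ .
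\]
This form is real, and it is symmetric because $\varrho\circ\delta=0$. Let
$V$ be a bounded, measurable, compactly supported real function on
$\R\times\Z^d$ and put
\[
C_V:=\int_\R\tau_t\big(N(V(t,\cdot))\big)\,\dd t\ .
\]
The electric potential $\lambda V$ drives a cyclic process, and
$\lambda^2\Q(C_V)/2$ is the heat it produces, to second order in $\lambda$. We
only use the following two properties of KMS states. The first is passivity
\cite{PW},
\begin{equation}\label{passive}
\Q(C)\ge0\ .
\end{equation}
The second is Bogoliubov's inequality \cite{GW}, \cite[Section 5.3.1]{BR}: for
all $A\in\U$,
\begin{equation}\label{bog}
|\varrho([C,A])|^2\le\tfrac\beta2\,\varrho(A^*A+AA^*)\,\Q(C)
\le\beta\,\|A\|^2\,\Q(C)\ .
\end{equation}

The averaged heat production has the kernel
\[
G(x,t):=\E\,\varrho\big(i[\tau_t(\delta(n_x)),n_0]\big)\ ,\qquad
\hat G(k,t):=\sum_x\e^{-ik\cdot x}G(x,t)\ .
\]
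Indeed, (\ref{cov}) and stationarity give
\begin{equation}\label{heat kernel}
\E\,\Q(C_V)=\sum_{x,y}\iint V(t,x)V(s,y)\,G(x-y,t-s)\,\dd t\,\dd s\ .
\end{equation}

\subsection{Macroscopic Conductivity}

For $w\in\R^d$, the dipole moment near the origin and the current at $z$ are
\[
X_w:=\sum_{x\in\Lambda_r}(w\cdot x)\,n_x\ ,\qquad
j_z:=\sum_x(x-z)\,i[h_z,n_x]\ .
\]

\begin{definition}[Macroscopic conductivity]\label{def cond}\mbox{}\newline
$\Sigma(t)$ is the real symmetric $d\times d$ matrix given by
\[
w\cdot\Sigma(t)w:=\E\,\varrho\big([X_w,[h_0,X_w]]\big)
+\int_0^t\sum_z\E\,\varrho\big(i[w\cdot j_0,\tau_s(w\cdot j_z)]\big)\,\dd s\ .
\]
\end{definition}

The two terms are the diamagnetic and the paramagnetic conductivity, as in
\cite{BPH,BP1}. In linear response, a homogeneous field $\mathcal E_tw$ induces
a current density whose scalar product with $w$ is
$\int_{-\infty}^tw\cdot\Sigma(t-s)w\,\mathcal E_s\,\dd s$.

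\begin{theorem}[Conductivity measures]\label{thm measures}\mbox{}\newline
\emph{(i)} For each $k\in\R^d$ there is a positive measure $\mu_k$ on $\R$ with
\[
\hat G(k,t)=\int\e^{i\nu t}\mu_k(\dd\nu)\ ,\qquad\mu_k(\R)\le D|k|^2\ .
\]
\emph{(ii)} For all $w\in\R^d$ and $t\in\R$,
\[
w\cdot\Sigma(t)w=-\frac12\sum_x(w\cdot x)^2G(x,t)
=\lim_{\kappa\to0}\kappa^{-2}\hat G(\kappa w,t)\ .
\]
\emph{(iii)} There is an even finite measure $\mu$, with values in the positive
semi--definite matrices, such that $\Sigma(t)=\int\cos(\nu t)\,\mu(\dd\nu)$.
\end{theorem}

\begin{proof}
See Section \ref{sec kernel}.
\end{proof}

Away from $\nu=0$, $\mu$ is the AC--conductivity measure of \cite{BPH}, up to
normalization. For $\eps>0$ we set
\begin{equation}\label{def sigma}
\sigma(\eps):=\max_{|w|=1}\int_0^\infty\e^{-\eps t}\,w\cdot\Sigma(t)w\,\dd t
=\max_{|w|=1}\int\frac{\eps}{\eps^2+\nu^2}\,w\cdot\mu(\dd\nu)w\ .
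\end{equation}
From the last expression,
\begin{equation}\label{mono}
\eps\sigma(\eps)\text{ is non--decreasing and at most }D\ ,\qquad
\sigma(\eps)/\eps\text{ is non--increasing}\ .
\end{equation}
The limit of $\sigma(\eps)$ as $\eps\downarrow0$ is the DC--conductivity. The
limit of $\eps\sigma(\eps)$ is the \emph{Drude weight} $\DD:=\|\mu(\{0\})\|$.
For systems with cubic symmetry all these matrices are scalar.

\subsection{Joule's Law at Finite Wave Length}

Theorem \ref{thm measures} (ii) relates $\mu_k$ to $\mu$ only in the limit
$k\to0$ at fixed time. The next result is uniform in the time scale $1/\eps$.

\begin{theorem}[Harnack inequality for the conductivity]\label{thm harnack}
\mbox{}\newline
Let $\eps\in(0,1]$. If $|k|\le\eps/(4v)$, then
\begin{equation}\label{harnack}
\int\frac{\eps}{\eps^2+\nu^2}\,\mu_k(\dd\nu)\le
\big(3\sigma(\eps)+D\eps\big)\,|k|^2\ .
\end{equation}
For all $k\in\R^d$,
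\begin{equation}\label{harnack all}
\int\frac{\eps^2}{\eps^2+\nu^2}\,\mu_k(\dd\nu)\le
D\,\eps\big(\sigma(\eps)+\eps\big)\big(|k|^2+\eps^{-2}|k|^4\big)\ .
\end{equation}
\end{theorem}

\begin{proof}
See Section \ref{sec harnack}.
\end{proof}

\section{Infinite Conductivity from Long--Range Order}\label{sec results}

\subsection{Three--Dimensional Systems}

\begin{theorem}[The conductivity controls the order]\label{thm main}
\mbox{}\newline
Let $d\ge1$ and let $B$ be local with non--zero charge. Then, for all $R>1$,
\[
\E\big[m_{3R}(B)^2\big]\le D(1+\beta)
\left(\int_{1/R}^1\frac{\eps^{d-4}}{\sigma(\eps)+\eps}\,\dd\eps\right)^{-1}.
\]
\end{theorem}

\begin{proof}
See Section \ref{sec pulses}.
\end{proof}

\begin{corollary}[ODLRO implies infinite conductivity]\label{cor main}
\mbox{}\newline
Let $d=3$. If the system has ODLRO, then
\[
\lim_{\eps\downarrow0}\sigma(\eps)=\infty\ ,\qquad
\limsup_{\eps\downarrow0}\frac{\sigma(\eps)}{\log(1/\eps)}=\infty\ ,\qquad
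\limsup_{\nu\downarrow0}\frac{\|\mu([-\nu,\nu])\|}{\nu}=\infty\ .
\]
\end{corollary}

\begin{proof}
Letting $R\to\infty$ in Theorem \ref{thm main} shows that
$\int_0^1(\sigma(s)+s)^{-1}s^{-1}\dd s$ is finite. This gives the second
assertion. By (\ref{mono}), $\sigma(s)\le2\sigma(\eps)$ for
$s\in[\eps/2,\eps]$. Hence
\[
\frac{\log2}{2(\sigma(\eps)+\eps)}\le
\int_{\eps/2}^{\eps}\frac{\dd s}{s(\sigma(s)+s)}\longrightarrow0\ ,
\]
which is the first assertion. If the third one failed, a dyadic decomposition
of (\ref{def sigma}) would show that $\sigma$ is bounded.
\end{proof}

\begin{remark}[Other dimensions and other charges]\mbox{}\newline
For $d=4$, ODLRO forces the polarizability
$\lim_{\eps\downarrow0}\sigma(\eps)/\eps$ to be infinite. If each $h_x$
conserves the dipole moment, then $\Sigma=0$ and there is no ODLRO for $d\le4$;
compare \cite{KS}. The charge may also be a spin component. Corollary
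\ref{cor main} then says that magnetic order transverse to this component, as
in the N\'eel phase of an isotropic antiferromagnet, makes the spin
conductivity infinite.
\end{remark}

\subsection{Two--Dimensional Systems}

Let $d=2$ and let the interaction be non--random. The translation invariant
$(\tau,\beta)$--KMS states form a non--empty weak$^*$--compact set
$\mathcal S_\beta$. Let $\DD_\beta$ be the supremum of their Drude weights. It
is attained, see Lemma \ref{lem corrector}. With $\tr$ the tracial state of
$\U$, the Gibbs state of a local Hamiltonian $H$ is
$\langle A\rangle_H:=\tr(A\e^{-\beta H})/\tr(\e^{-\beta H})$.

\begin{theorem}[The Drude weight controls the decay exponent]\label{thm 2d}
\mbox{}\newline
Let $B$ be local with charge $q\neq0$, and let $\eta>0$ satisfy
$2\pi\beta\eta\,\DD_\beta<q^2$. Then there is a constant $D$ such that
\[
\big|\langle\chi_x(B^*)B\rangle_H\big|\le D\,|x|^{-\eta}
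\]
for all $x\neq0$ and all $H=\sum_{y\in\Lambda_{3|x|}}h_y+W$, where $W$ is any
even self--adjoint local element supported outside $\Lambda_{2|x|}$.
\end{theorem}

\begin{proof}
See Section \ref{sec rot}.
\end{proof}

The bound passes to infinite volume limits with arbitrary boundary conditions.
Suppose that such a limit satisfies
$\limsup_{|x|\to\infty}|x|^\eta|\langle\chi_x(B^*)B\rangle|>0$ for some
$\eta>0$. Then $\DD_\beta\ge q^2/(2\pi\beta\eta)$, since otherwise the theorem
would apply with a larger exponent. This is (\ref{intro 2d}). For $\eta=1/4$
the right hand side is $2q^2/(\pi\beta)$, the universal value of \cite{NK}.

\subsection{Hard--Core Bosons}

Let $S^1_x,S^2_x,S^3_x$ be spin--$1/2$ operators and let $e_1,\dots,e_d$ be the
canonical basis of $\R^d$. Hard--core bosons at half filling correspond to
\[
n_0=S^3_0+\tfrac12\ ,\qquad
h_0=-\sum_{a=1}^d\big(S^1_0S^1_{e_a}+S^2_0S^2_{e_a}\big)\ .
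\]
Take the Gibbs states on tori of even side with the additional term
$-\lambda\sum_xS^1_x$. Let $\varrho$ be a limit point obtained by sending first
the volume to infinity and then $\lambda\downarrow0$. It is a translation
invariant KMS state. For $d\ge3$ and large $\beta$, its order parameter
$\mathrm m:=\varrho(S^1_0)$ is strictly positive \cite{DLS,KT2}.

\begin{theorem}[Positive Drude weight of a condensate]\label{thm xy}
\mbox{}\newline
In this state, $\mu(\{0\})\ge\mathrm m^2\,\mathrm{Id}$.
\end{theorem}

\begin{proof}
See Section \ref{sec xy}.
\end{proof}

\section{Technical Proofs}\label{sec proofs}

Sections \ref{sec kernel}--\ref{sec pulses} prove Theorems \ref{thm measures},
\ref{thm harnack} and \ref{thm main}, in this order. Sections \ref{sec rot} and
\ref{sec xy} depend only on Section \ref{sec kernel}. We fix a smooth
$\varphi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$,
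and we write $\sinc s:=s^{-1}\sin s$.

\subsection{The Kernel of the Heat Production}\label{sec kernel}

Put $c_{z,x}:=i[h_z,n_x]$. This element is even and neutral, it is supported in
$z+\Lambda_r$, and it vanishes unless $|x-z|\le r$. Moreover,
\begin{equation}\label{c}
\sum_xc_{z,x}=0\ ,\qquad\sum_zc_{z,x}=\delta(n_x)\ ,\qquad
\sum_xx\,c_{z,x}=j_z\ .
\end{equation}

\begin{lemma}[Charge conservation and locality]\label{lem cons}\mbox{}\newline
\emph{(i)} $\sum_x[\tau_t(n_x),B]=\sum_x[n_x,B]$ for all local $B$ and
$t\in\R$.\newline
\emph{(ii)} $G$ is real, $G(-x,-t)=G(x,t)$ and $\sum_xG(x,t)=0$.\newline
\emph{(iii)} For $b\in[0,1]$,
$\ \sum_x(1+|x|^2)\,\e^{b|x|}\,|G(x,t)|\le D(1+|t|)^{d+2}\e^{bv|t|}$.
\end{lemma}

\begin{proof}
(i) The time derivative of the left hand side is
$\sum_{x,z}[\tau_t(c_{z,x}),B]$. By (\ref{LR}), this series converges absolutely
and locally uniformly in $t$. Summing over $x$ first gives zero.

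(ii) The first two claims follow from the reality and symmetry of $\Q$ together
with (\ref{cov}). The third follows by differentiating (i) with $B=n_0$.

(iii) By (\ref{LR}), $|G(x,t)|\le D\min\{1,\e^{2(v|t|-|x|)}\}$. Thus
$\e^{b|x|}|G(x,t)|$ is at most $D\e^{bv|t|}$ for $|x|\le v|t|$, and at most
$D\e^{bv|t|}\e^{-(|x|-v|t|)}$ otherwise. Summation gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm measures}]
(i) By (\ref{passive}) and (\ref{heat kernel}), $G$ defines a positive
quadratic form on real functions $V$. Since $G$ is real and even, the
associated Hermitian form is positive on complex functions. Evaluate it at
$V(t,x)=f(t)\e^{ik\cdot x}\mathbf 1_{\Lambda_R}(x)$, divide by $|\Lambda_R|$ and
let $R\to\infty$. This gives
\[
\iint\overline{f(t)}f(s)\,\hat G(k,t-s)\,\dd t\,\dd s\ge0\ ,\qquad
f\in C_0^\infty(\R)\ .
\]
The function $\hat G(k,\cdot)$ is continuous, so Bochner's theorem provides
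$\mu_k$. By Lemma \ref{lem cons},
\[
\mu_k(\R)=\hat G(k,0)=\sum_x(\cos(k\cdot x)-1)\,G(x,0)\le D|k|^2\ .
\]

(ii) By (i), $|\hat G(k,t)|\le D|k|^2$. Therefore
\begin{equation}\label{first moment}
\sum_xx\,G(x,t)=0\ ,
\end{equation}
and the second equality in (ii) follows from Taylor's formula. For the first
one, (\ref{cov}) and stationarity give
\begin{align*}
\sum_x(w\cdot x)^2G(x,0)&=\sum_{x,y}(w\cdot x-w\cdot y)^2\,
\E\,\varrho\big(i[c_{0,x},n_y]\big)\ ,\\
\sum_x(w\cdot x)^2\partial_tG(x,t)&=\sum_{x,y,z}(w\cdot x-w\cdot y)^2\,
\E\,\varrho\big(i[c_{0,y},\tau_t(c_{z,x})]\big)\ .
\end{align*}
These series converge absolutely by (\ref{LR}). Expand the squares. By
(\ref{c}) and the neutrality of $c_{0,x}$, only the mixed terms
$-2(w\cdot x)(w\cdot y)$ contribute. After multiplication by $-1/2$, the first
line becomes the diamagnetic term of Definition \ref{def cond}, because
$w\cdot j_0=i[h_0,X_w]$. The second line becomes the integrand of the
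paramagnetic term.

(iii) By (ii), $t\mapsto w\cdot\Sigma(t)w$ is continuous and even, and it is a
pointwise limit of functions of positive type. Apply Bochner's theorem again
and polarize in $w$.
\end{proof}

\subsection{Positivity at Complex Wave Numbers}\label{sec harnack}

Fix a unit vector $w\in\R^d$. For $\kappa\in\mathbb C$ with $|\im\kappa|\le1$,
define
\[
\Gamma(\kappa,t):=\sum_x
\frac{\e^{-i\kappa w\cdot x}-1+i\kappa\,w\cdot x}{\kappa^2}\,G(x,t)\ ,
\]
where the fraction is extended continuously to $\kappa=0$. By Lemma
\ref{lem cons} (ii) and (\ref{first moment}),
$\Gamma(\kappa,t)=\kappa^{-2}\hat G(\kappa w,t)$ for real $\kappa\neq0$. Also,
$\Gamma(0,t)=w\cdot\Sigma(t)w$. Since
$|\e^\zeta-1-\zeta|\le|\zeta|^2\e^{|\re\zeta|}$, Lemma \ref{lem cons} (iii)
yields
\[
|\Gamma(\kappa,t)|\le D(1+t)^{d+2}\e^{v|\im\kappa|t}\ ,\qquad t\ge0\ ,
\]
uniformly in $\re\kappa$. Consequently,
\[
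F(\kappa,z):=\int_0^\infty\e^{-zt}\,\Gamma(\kappa,t)\,\dd t
\]
is holomorphic on the domain $\{|\im\kappa|<1,\ \re z>v|\im\kappa|\}$, and there
\begin{equation}\label{F bound}
|F(\kappa,z)|\le D\Big(1+\big(\re z-v|\im\kappa|\big)^{-d-3}\Big)\ .
\end{equation}
For real $\kappa\neq0$ and $\re z>0$, Theorem \ref{thm measures} (i) gives
\begin{equation}\label{F pos}
\re F(\kappa,z)=\kappa^{-2}\int\frac{\re z}{|z-i\nu|^2}\,\mu_{\kappa w}(\dd\nu)
\ge0\ .
\end{equation}
By continuity, $\re F(0,z)\ge0$ as well. This positivity almost survives when
$\kappa$ leaves the real axis.

\begin{lemma}[Passivity in a complex neighborhood]\label{lem tube}
\mbox{}\newline
There is a constant $D_0$, depending only on $d,r,J,\|n_0\|$, such that
$\re F(\kappa,\eps)\ge-D_0\eps$ whenever $\eps\in(0,1]$ and
$|\im\kappa|\le\eps/(2v)$.
\end{lemma}

\begin{proof}
Write $\kappa=\kappa_0+i\xi\eps$ with $\kappa_0,\xi\in\R$ and $|\xi|\le1/(2v)$.
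For $\alpha>0$ consider
\[
f(\zeta):=\re F(\kappa_0+i\xi\zeta,\ \zeta+\alpha)\ ,\qquad0\le\re\zeta\le1\ .
\]
The first argument has imaginary part $\xi\re\zeta$, and
\[
\re(\zeta+\alpha)-v|\xi|\re\zeta\ge\alpha+\tfrac12\re\zeta\ .
\]
Hence $f$ is harmonic near the closed strip and, by (\ref{F bound}), bounded on
it. On the line $\re\zeta=0$ the first argument is real, so $f\ge0$ by
(\ref{F pos}). On the line $\re\zeta=1$, (\ref{F bound}) gives $f\ge-D_0$ with
$D_0$ independent of $\alpha$. The minimum principle for bounded harmonic
functions on a strip implies $f(\zeta)+D_0\re\zeta\ge0$. Take $\zeta=\eps$ and
let $\alpha\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm harnack}]
The case $k=0$ is trivial. Let $k\neq0$ and $w:=k/|k|$. By Lemma
\ref{lem tube}, $\kappa\mapsto\re F(\kappa,\eps)+D_0\eps$ is a non--negative
harmonic function on the disc $|\kappa|<\eps/(2v)$. Its value at the center is
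at most $\sigma(\eps)+D_0\eps$. By Harnack's inequality, its values on the
concentric disc of half the radius are at most three times that number. With
$\kappa=|k|$, (\ref{F pos}) gives (\ref{harnack}).

This proves (\ref{harnack all}) for $4v|k|\le\eps$. Next, suppose that
$\eps<\eps':=4v|k|\le1$. The left hand side of (\ref{harnack all}) increases
with $\eps$. By (\ref{harnack}) at $\eps'$ and (\ref{mono}), it is at most
\[
D\,\eps'\big(\sigma(\eps')+\eps'\big)|k|^2\le
D\,(\eps'/\eps)^2\,\eps\big(\sigma(\eps)+\eps\big)|k|^2\ ,
\]
as required. Finally, if $4v|k|>1$, it is at most $\mu_k(\R)\le D|k|^4$, which
is also sufficient.
\end{proof}

\subsection{Voltage Pulses on Many Scales}\label{sec pulses}

For $L\ge1$ define the pulse
\[
g_L(x):=\varphi(|x|/L)\ ,\qquad T_L:=\frac L{8v}\ ,\qquad
C_L:=\frac1{T_L}\int_0^{T_L}\tau_t(N(g_L))\,\dd t\ ,
\]
and the number
\[
\gamma(L):=L^{d-3}\big(\sigma(1/L)+1/L\big)\ \ge\ L^{-3}\ .
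\]
The next lemmata show that the pulse produces heat at most $D\gamma(L)$, that
it rotates the phase at the origin, and that the heat of pulses on different
scales is almost additive.

\begin{lemma}[Heat of one pulse]\label{lem one}\mbox{}\newline
$\E\,\Q(C_L)\le D\gamma(L)$.
\end{lemma}

\begin{proof}
Let $\hat g_L(k):=\sum_x\e^{-ik\cdot x}g_L(x)$. By (\ref{heat kernel}) and
Theorem \ref{thm measures} (i),
\[
\E\,\Q(C_L)=\int_{[-\pi,\pi]^d}\frac{\dd k}{(2\pi)^d}\,|\hat g_L(k)|^2
\int\sinc^2(\nu T_L/2)\,\mu_k(\dd\nu)\ .
\]
With $\eps=1/L$ we have $\sinc^2(\nu T_L/2)\le D\eps^2/(\eps^2+\nu^2)$. The
first and second differences of $g_L$ are bounded by $D/L$ and $D/L^2$, and they
vanish outside a set of at most $DL^d$ sites. By Parseval's identity,
\[
\int_{[-\pi,\pi]^d}\big(|k|^2+L^2|k|^4\big)|\hat g_L(k)|^2\,\dd k\le DL^{d-2}\ .
\]
Now apply (\ref{harnack all}).
\end{proof}

\begin{lemma}[Effect and independence of the pulses]\label{lem effect}
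\mbox{}\newline
\emph{(i)} Let $B$ be local with charge $q$. If $A$ is local, supported outside
$\Lambda_{3L}$, and $\|A\|\le1$, then $\|[C_L,AB]-qAB\|\le D\e^{-L}$.\newline
\emph{(ii)} If $L'\ge8L$, then $|\Q(C_{L'},C_L)|\le D\e^{-L'}$.
\end{lemma}

\begin{proof}
(i) Let $0\le t\le T_L$, so that $vt\le L/8$. The supports of $g_L$ and $A$ are
at distance at least $L$. By (\ref{LR}),
\[
\|[\tau_t(N(g_L)),A]\|\le DL^d\e^{2(L/8-L)}\le D\e^{-L}\ .
\]
Since $g_L=1$ on $\Lambda_L$, Lemma \ref{lem cons} (i) and (\ref{LR}) give
\[
\|[\tau_t(N(g_L)),B]-qB\|\le\sum_{|x|>L}\|[\tau_t(n_x),B]\|
\le D\sum_{|x|>L}\e^{2(L/8-|x|)}\le D\e^{-L}\ .
\]
Combine the two bounds with the Leibniz rule and average over $t$.

(ii) We have $\delta(N(g_{L'}))=\sum_zi[h_z,N(g_{L'})]$. As $h_z$ is neutral,
the term indexed by $z$ vanishes if $g_{L'}$ is constant on $z+\Lambda_r$. There
remain at most $DL'^d$ even terms of norm at most $D$, each supported in a
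translate of $\Lambda_r$ contained in $\{|x|\ge L'-2r\}$. The function $g_L$ is
supported in $\Lambda_{L'/4}$, and the times occurring in $C_L$ and $C_{L'}$
differ by at most $L'/(8v)$. Thus (\ref{LR}) gives
\[
\|[\delta(C_{L'}),C_L]\|\le DL'^{2d}\e^{2(L'/8-3L'/4)}\le D\e^{-L'}\ .
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $L$ run over the numbers $1,8,8^2,\dots$ that do not exceed $R$, and define
\[
P:=\sum_L\frac1{\gamma(L)}\ ,\qquad p_L:=\frac1{P\gamma(L)}\ ,\qquad
C:=\sum_Lp_LC_L\ .
\]
Then $\sum_Lp_L=1$ and $p_L\le L^3/P$. Also, $P\ge1/\gamma(1)\ge1/D$ by
(\ref{mono}). Lemmata \ref{lem one} and \ref{lem effect} (ii) imply
\begin{equation}\label{total heat}
\E\,\Q(C)\le D\sum_Lp_L^2\gamma(L)+D\sum_{L<L'}p_Lp_{L'}\e^{-L'}
\le\frac DP+\frac D{P^2}\le\frac DP\ .
\end{equation}
Let $A$ be local, supported outside $\Lambda_{3R}$, with $\|A\|\le1$. By Lemma
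\ref{lem effect} (i),
\[
\|[C,AB]-qAB\|\le D\sum_Lp_L\e^{-L}\le D/P\ .
\]
Together with (\ref{bog}) this yields, for every $\omega$,
\[
|q|\,|\varrho(AB)|\le\|B\|\sqrt{\beta\,\Q(C)}+D/P\ .
\]
The right hand side does not depend on $A$. We take the supremum over $A$,
square, and use (\ref{total heat}) to obtain
$\E[m_{3R}(B)^2]\le D(1+\beta)/P$.

It remains to compare $P$ with the integral. For $\eps\in[1/(8L),1/L]$,
(\ref{mono}) gives $\sigma(\eps)+\eps\ge(\sigma(1/L)+1/L)/8$. Hence
\[
\int_{1/(8L)}^{1/L}\frac{\eps^{d-4}}{\sigma(\eps)+\eps}\,\dd\eps
\le\frac D{\gamma(L)}\ .
\]
These intervals cover $[1/R,1]$, so the integral in the theorem is at most
$DP$.
\end{proof}

\subsection{Corrected Complex Rotations}\label{sec rot}

We work under the hypotheses of Theorem \ref{thm 2d}. In this subsection,
constants may also depend on $\beta$, $\eta$ and on objects fixed along the
way, but never on $x$ or $W$. Choose $\DD_1,\DD_2$ with
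\[
\DD_\beta<\DD_1<\DD_2\ ,\qquad 2\pi\beta\eta\,\DD_2\le q^2\ .
\]
Given a pair $u=(u_1,u_2)$ of even self--adjoint local elements and $w\in\R^2$,
let $U_w$ be the formal sum $\sum_y\chi_y(w\cdot u)$ and set
\begin{equation}\label{K}
K_w:=[X_w,[h_0,X_w]]+2[U_w,[h_0,X_w]]+[U_w,[h_0,U_w]]\ .
\end{equation}
Only finitely many terms contribute. So $K_w$ is even, self--adjoint and local,
and it is a quadratic form in $w$.

\begin{lemma}[Local corrector]\label{lem corrector}\mbox{}\newline
The supremum $\DD_\beta$ is attained. Furthermore, $u$ can be chosen so that
$\varrho(K_w)\le\DD_1|w|^2$ for all $\varrho\in\mathcal S_\beta$ and $w\in\R^2$.
\end{lemma}

\begin{proof}
Let $\varrho\in\mathcal S_\beta$ and $|w|=1$. For even local elements put
\[
\{A,A'\}:=\sum_y\varrho\big(i[A,\chi_y(A')]\big)\ .
\]
This bracket is antisymmetric by translation invariance. For
$A,A'\in\U_{\Lambda_l}$, $l\ge1$, it is bounded by $Dl^2\|A\|\|A'\|$. Write
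$j:=w\cdot j_0=i[h_0,X_w]$. Translation invariance turns (\ref{K}) into
\begin{equation}\label{rho K}
\varrho(K_w)=w\cdot\Sigma(0)w+2\{j,w\cdot u\}+\{\delta(w\cdot u),w\cdot u\}\ .
\end{equation}
For $\eps>0$ consider
\[
u^\eps:=\int_0^\infty\e^{-\eps s}\tau_s(j_0)\,\dd s\ ,\qquad
u^{\eps,l}:=\int_0^{l/(2v)}\e^{-\eps s}\tau^{(l)}_s(j_0)\,\dd s\ ,
\]
where $\tau^{(l)}$ is generated by $\sum_{y\in\Lambda_{l-r}}h_y$. The components
of $u^{\eps,l}$ are even, self--adjoint and, for $l\ge r$, supported in
$\Lambda_l$. By Duhamel's formula and (\ref{LR}), $u^{\eps,l}\to u^\eps$
exponentially fast as $l\to\infty$. Since $\delta$ is closed and has norm at
most $Dl^2$ on $\U_{\Lambda_l}$, also
$\delta(u^{\eps,l})\to\delta(u^\eps)$ exponentially fast. By telescoping, the
right hand side of (\ref{rho K}) at $u=u^{\eps,l}$ converges to the same
expression at $u=u^\eps$, uniformly in $\varrho$ and $w$.

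Integration by parts gives $\delta(u^\eps)=\eps u^\eps-j_0$. By antisymmetry,
the last bracket in (\ref{rho K}) at $u=u^\eps$ is $-\{j,w\cdot u^\eps\}$. In
view of Definition \ref{def cond}, the limit therefore equals
\[
w\cdot\Sigma(0)w+\int_0^\infty\e^{-\eps s}\{j,\tau_s(j)\}\,\dd s
=\eps\int_0^\infty\e^{-\eps s}\,w\cdot\Sigma(s)w\,\dd s\ .
\]
Its maximum over $|w|=1$ is $\eps\sigma(\eps)$. The uniform convergence shows
that $\eps\sigma(\eps)$ is a continuous function of
$\varrho\in\mathcal S_\beta$. As $\eps\downarrow0$ it decreases to the Drude
weight, which is thus upper semi--continuous and attains its supremum. The open
sets $\{\varrho:\eps\sigma(\eps)<\DD_1\}$ increase to the compact set
$\mathcal S_\beta$, so one of them equals $\mathcal S_\beta$. For this $\eps$,
take $u:=u^{\eps,l}$ with $l$ large.
\end{proof}

From now on $u$ is fixed. Let $Q\subset\Z^2$ be a square of $M\times M$ sites.
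We call a self--adjoint local element $\tilde H$ \emph{admissible on $Q$} if
\[
\|i[\tilde H,A]-\delta(A)\|\le M^{-1}|X|\,\|A\|\ ,\qquad X\subset Q,\
A\in\U_X\ .
\]

\begin{lemma}[Local equilibrium]\label{lem local}\mbox{}\newline
There is $M\in\mathbb N$ such that, for every square $Q$ of side $M$ and every
$\tilde H$ admissible on $Q$,
\[
\sum_{y\in Q}\langle\chi_y(K_w)\rangle_{\tilde H}\le\DD_2\,M^2|w|^2\ ,\qquad
w\in\R^2\ .
\]
\end{lemma}

\begin{proof}
We use the Roepstorff--Araki--Sewell criterion \cite[Theorem 5.3.15]{BR}. It
says that a state $\varrho$ is $(\tau,\beta)$--KMS if and only if
\begin{equation}\label{eeb}
-i\beta\,\varrho(A^*\delta(A))\ge
\varrho(A^*A)\log\frac{\varrho(A^*A)}{\varrho(AA^*)}
\end{equation}
for all $A$ in the domain of $\delta$. The function $s\log(s/s')$ is jointly
convex and lower semi--continuous. In particular, it is enough to check
(\ref{eeb}) on the core of local elements.

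Suppose that the lemma fails for every $M$, with data $Q_M$, $\tilde H_M$ and
unit vectors $w_M$. Along a subsequence, $w_M\to w$ and the states
$M^{-2}\sum_{y\in Q_M}\langle\chi_y(\cdot)\rangle_{\tilde H_M}$ converge to a
translation invariant state $\varrho$ with $\varrho(K_w)\ge\DD_2$. Fix a local
$A$. For all $y\in Q_M$ except a fraction $\mathcal O(1/M)$, the element
$\chi_y(A)$ is supported in $Q_M$. The Gibbs state of $\tilde H_M$ satisfies
(\ref{eeb}) for $\chi_y(A)$, with $i[\tilde H_M,\cdot]$ in place of $\delta$.
Average over these $y$, use convexity and admissibility, and let $M\to\infty$.
This proves (\ref{eeb}) for $\varrho$. Hence $\varrho\in\mathcal S_\beta$, which
contradicts Lemma \ref{lem corrector}.
\end{proof}

Fix such an $M$. Let $\ell\ge1$ be a large constant, chosen below. Since the
theorem is trivial for bounded $|x|$, we may assume that $R:=|x|/8$ is much
larger than $\ell$, $M$ and the radii of the supports of $h_0$, $u$ and $B$.
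With $a:=q/(2\pi\beta\DD_2)$, define for $y\in\R^2$
\[
\psi(y):=\int_\ell^R\varphi(|y|/s)\,\frac{\dd s}s\ ,\qquad
g(y):=a\big(\psi(y)-\psi(y-x)\big)\ ,\qquad b_y:=\nabla g(y)\ .
\]
The function $\psi$ equals $\log(R/\ell)$ for $|y|\le\ell$ and vanishes for
$|y|\ge2R$. Its radial derivative is
$(\varphi(|y|/\ell)-\varphi(|y|/R))/|y|$. Put
$\mathsf d_y:=\ell+\min\{|y|,|y-x|\}$. Then, with constants independent of
$\ell$,
\begin{equation}\label{g bounds}
|b_y|\le D\mathsf d_y^{-1}\ ,\qquad|\nabla^2g(y)|\le D\mathsf d_y^{-2}\ ,\qquad
\mathsf d_{y'}^{-1}\le(1+|y-y'|)\,\mathsf d_y^{-1}\ ,
\end{equation}
and
\begin{equation}\label{g sums}
\sum_{y\in\Z^2}\mathsf d_y^{-3}\le D\ ,\qquad
\sum_{y\in\Z^2}|b_y|^2\le4\pi a^2\log R+D\ .
\end{equation}
Finally, set
\[
U:=\sum_y\chi_y(b_y\cdot u)\ ,\qquad\Theta:=\e^{N(g)}\e^{U}\ ,\qquad
K:=\frac12\sum_y\chi_y(K_{b_y})\ .
\]

\begin{lemma}[Cost of the rotation]\label{lem cost}\mbox{}\newline
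If $\ell$ is large enough, the self--adjoint part of $\Theta^{-1}H\Theta$ is
bounded from below by $H-K-D$.
\end{lemma}

\begin{proof}
$\Theta$ commutes with $W$, and with $h_y$ for $y\notin\Lambda_{3|x|}$. Since
$h_y$ is neutral, $\e^{-N(g)}h_y\e^{N(g)}=\e^{-N_y}h_y\e^{N_y}$, where
$N_y:=\sum_{z\in y+\Lambda_r}(g(z)-g(y))n_z$. By (\ref{g bounds}),
\[
\|N_y\|\le D\mathsf d_y^{-1}\ ,\qquad
\|N_y-\chi_y(X_{b_y})\|\le D\mathsf d_y^{-2}\ .
\]
With $\ad_A:=[A,\cdot]$ we have
\begin{equation}\label{series}
\Theta^{-1}h_y\Theta=\sum_{p,p'\ge0}\frac{(-1)^{p+p'}}{p!\,p'!}\,
\ad_U^{\,p}\,\ad_{N_y}^{\,p'}(h_y)\ .
\end{equation}
Let $A\in\U_{y+\Lambda_r}$ and $p\ge1$. Expand $\ad_U^{\,p}(A)$ into nested
commutators. Each new factor must overlap the support of the previous ones,
which grows by a bounded number of sites per step. So there are at most $D^pp!$
non--zero terms, and they involve only coefficients $b_{y'}$ with
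$|y-y'|\le Dp$. By (\ref{g bounds}), each such coefficient is bounded both by
$D/\ell$ and by $Dp/\mathsf d_y$. With $p_0:=\min\{p,3\}$, this gives
\[
\|\ad_U^{\,p}(A)\|\le p!\,D^p\,\ell^{-(p-p_0)}(p/\mathsf d_y)^{p_0}\|A\|\ ,
\]
where $D$ does not depend on $\ell$. For $\ell\ge2D$, the terms of
(\ref{series}) with $p+p'\ge3$ therefore have total norm at most
$D\mathsf d_y^{-3}$.

The terms with $p+p'=1$ are skew--adjoint. Those with $p+p'=2$ add up to
\[
-\tfrac12\big([N_y,[h_y,N_y]]+2[U,[h_y,N_y]]+[U,[h_y,U]]\big)\ .
\]
In this expression we replace $N_y$ by $\chi_y(X_{b_y})$ and each $b_{y'}$ by
$b_y$. By (\ref{g bounds}), the error has norm at most $D\mathsf d_y^{-3}$, and
the result is $-\chi_y(K_{b_y})/2$. Summing over $y$ and using (\ref{g sums})
proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm 2d}]
Let $A:=\chi_x(B^*)B$. For large $\ell$, the function $g$ equals
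$a\log(R/\ell)$ on the support of $B$ and $-a\log(R/\ell)$ on that of
$\chi_x(B^*)$, and $U$ commutes with $A$. Hence
$\Theta^{-1}A\Theta=(R/\ell)^{-2qa}A$. Every matrix $Y$ satisfies
$\tr|\e^Y|\le\tr\e^{(Y+Y^*)/2}$ \cite[Theorem IX.3.1]{Bha}. With Lemma
\ref{lem cost} we deduce that
\[
\big|\tr(A\e^{-\beta H})\big|
=\big|\tr\big(\Theta^{-1}A\Theta\,\e^{-\beta\Theta^{-1}H\Theta}\big)\big|
\le D\,R^{-2qa}\,\tr\e^{-\beta(H-K)}\ .
\]
The function $s\mapsto\log\tr\e^{-\beta(H-sK)}$ is convex, so
\begin{equation}\label{almost}
|\langle A\rangle_H|\le D\,R^{-2qa}\exp\big(\beta\langle K\rangle_{H-K}\big)\ .
\end{equation}
Tile $\Z^2$ by squares of side $M$. Since $\|K_{b_y}\|\le D\ell^{-2}$, we can fix
$\ell$ so large that $H-K$ is admissible on each tile that meets the support of
$y\mapsto b_y$. On each of these tiles we replace $b_y$ by its value at one
corner, apply Lemma \ref{lem local}, and undo the replacement. By
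(\ref{g bounds}), the error is at most $D\mathsf d_y^{-3}$ per site. Thus
(\ref{g sums}) gives
\[
\langle K\rangle_{H-K}\le\frac{\DD_2}2\sum_y|b_y|^2+D
\le2\pi a^2\DD_2\log R+D\ .
\]
Inserting this in (\ref{almost}) leaves the power
$2\pi\beta\DD_2a^2-2qa=-q^2/(2\pi\beta\DD_2)\le-\eta$ of $R=|x|/8$.
\end{proof}

\subsection{Gaussian Domination and the Drude Weight}\label{sec xy}

\begin{proof}[Proof of Theorem \ref{thm xy}]
Let $-\Delta$ be the graph Laplacian of $\Z^d$, with symbol
$E(k):=2\sum_a(1-\cos k_a)$. For a finitely supported real $g$, put
$A_g:=\sum_x(-\Delta g)(x)S^2_x$. On a large even torus, with Hamiltonian
$H_\lambda$, let $(\cdot,\cdot)$ be the Duhamel two--point function. We use two
inequalities from \cite{DLS}, valid for self--adjoint $C$:
\[
\beta\,(A_g,A_g)\le\sum_xg(x)(-\Delta g)(x)\ ,\qquad
|\langle[C,A_g]\rangle|^2\le
\beta\,(A_g,A_g)\,\langle[C,[H_\lambda,C]]\rangle\ .
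\]
The first is Gaussian domination and the second is Bogoliubov's inequality. The
field $\lambda$ does not affect Gaussian domination: $S^1$ and $S^2$ can be
represented by real matrices simultaneously, and the field term is a reflection
symmetric sum of real one--site terms. In the limit defining $\varrho$ we obtain
\begin{equation}\label{gd}
|\varrho([C,A_g])|^2\le\Q(C)\sum_xg(x)(-\Delta g)(x)
\end{equation}
for local self--adjoint $C$. Since the local elements are a core, (\ref{gd})
holds for all self--adjoint $C$ in the domain of $\delta$.

Fix $T>0$ and take $C:=T^{-1}\int_0^T\tau_t(N(g))\,\dd t$. Then
\[
\varrho(i[C,A_g])=\sum_{x,y}(-\Delta g)(x)\,g(y)\,f(y-x)\ ,\qquad
f(y):=\frac1T\int_0^T\varrho\big(i[\tau_t(n_y),S^2_0]\big)\,\dd t\ .
\]
By (\ref{LR}) the function $f$ is summable, and by Lemma \ref{lem cons} (i) its
sum is $\varrho(i[S^3_0,S^2_0])=\mathrm m$. For small $k\neq0$, insert
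$g(x)=\cos(k\cdot x)\mathbf 1_{\Lambda_R}(x)$ in (\ref{gd}), divide by
$(|\Lambda_R|/2)^2$ and let $R\to\infty$. By (\ref{heat kernel}),
\[
E(k)\Big(\sum_yf(y)\cos(k\cdot y)\Big)^2\le
\frac1{T^2}\int_0^T\!\!\int_0^T\re\hat G(k,t-s)\,\dd t\,\dd s\ .
\]
Now put $k=\kappa w$ with $|w|=1$, divide by $\kappa^2$ and let $\kappa\to0$.
Theorem \ref{thm measures} and dominated convergence give
\[
\mathrm m^2\le\int\sinc^2(\nu T/2)\;w\cdot\mu(\dd\nu)w\ .
\]
As $T\to\infty$, the right hand side tends to $w\cdot\mu(\{0\})w$.
\end{proof}

\end{document}
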